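\documentclass[12pt,twoside]{amsart}

\usepackage{amssymb}
\usepackage[left=3.2cm,top=3.8cm,right=3.2cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\fdim}{dim_F}
\DeclareMathOperator{\reg}{reg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Optimal smoothness of self-similar measures]{Self-similar measures: optimal smoothness as the contraction ratio tends to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s showed in 1940 that typical Bernoulli convolutions become arbitrarily smooth as the contraction ratio $a$ tends to $1$. We find the exact asymptotics: for $a$ outside a Lebesgue null set, the density has $(\log 2+o(1))/(1-a)$ derivatives, and no parameter does better. This is twice what square-root cancellation would give. We obtain the corresponding sharp result, for smoothness and for Fourier dimension, for every homogeneous self-similar measure on the line, and we extend Erd\H{o}s' theorem to non-homogeneous self-similar measures. The main step is to show, by means of a restricted projection theorem, that for almost every ratio close to $1$ \emph{all} geometric progressions are nearly equidistributed modulo $1$.
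\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\mu$ be a compactly supported probability measure on $\R$. We write $e(x)=e^{2\pi i x}$ and $\wh\mu(\xi)=\int e(\xi x)\,d\mu(x)$. The \emph{Fourier dimension} of $\mu$, which we allow to exceed $1$, is
\[
\fdim(\mu)=2\sup\{\sigma\ge 0: \wh\mu(\xi)=O(|\xi|^{-\sigma})\}.
\]
When it is large, it measures smoothness. Let $\reg(\mu)$ be the supremum of the real numbers $\alpha>0$ such that $\mu$ has a density in the H\"older class $C^\alpha(\R)$, with $\reg(\mu)=0$ if there are none. It is classical that
\begin{equation}\label{eq:reg}
\tfrac12\fdim(\mu)-1\le \reg(\mu)\le \tfrac12\fdim(\mu).
\end{equation}

For $a,p\in(0,1)$, the Bernoulli convolution $\nu_a^p$ is the law of $\sum_{j\ge0}\pm a^j$, where the signs are independent and equal to $+$ with probability $p$. By symmetry we may take $p\ge 1/2$. We write $\nu_a=\nu_a^{1/2}$, and $s_a=\log 2/\log(1/a)$ for its similarity dimension. How smooth is $\nu_a$ when $a$ is close to $1$? The mass near an endpoint of the support shows that $\reg(\nu_a)\le s_a-1$ for $a\ge1/2$, and equality holds at Wintner's parameters $a=2^{-1/k}$ \cite{Wintner}. Erd\H{o}s \cite{Erdos} proved that $\reg(\nu_a)\to\infty$ as $a\uparrow1$ outside a null set, and Kahane \cite{Kahane} estimated the dimension of the exceptions.

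The best lower bounds known to us come from transversality. Solomyak \cite{Solomyak95} proved that $\nu_a$ has a density in $L^2$ for almost every $a>1/2$. Peres and Schlag \cite{PeresSchlag} showed that, for almost every $a\in(1/2,0.649)$, the density has derivatives in $L^2$ of all orders below $(s_a-1)/2$. Since $\nu_a$ is a convolution of $k$ scaled copies of $\nu_{a^k}$, this gives roughly $s_a/5$ derivatives for almost every $a$ near $1$. The exponent $(s_a-1)/2$ expresses square-root cancellation, so even if their estimate were extended to all of $(1/2,1)$, a factor of two would remain between the lower and upper bounds.

Other work has concentrated on weaker regularity for more parameters. Shmerkin \cite{Shmerkin19} obtained continuous densities for $a>2^{-1/2}$ outside a set of dimension zero. Mosquera and Shmerkin \cite{MS}, whose paper was our starting point, used a quantitative Erd\H{o}s--Kahane argument to show that the Frostman exponent of $\nu_a^p$ tends to $1$ at an explicit rate, with no exceptions. Varj\'u \cite{Varju} gave explicit parameters near $1$ with absolutely continuous $\nu_a$, and Kittle and Kogler \cite{KK} gave explicit parameters with a continuous density.

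Our main result closes the gap for typical parameters. To first order, the upper bound is the truth.

\begin{thm}\label{thm:BC}
There is a Lebesgue null set $\cN\subset(0,1)$ with the following property. For every $\e>0$ there is $a_0<1$ such that, for all $a\in(a_0,1)\setminus\cN$ and all $p\in[1/2,1)$,
\[
\frac{\log(1/p)-\e}{\log(1/a)}\le\reg(\nu_a^p)\le\tfrac12\fdim(\nu_a^p)\le\frac{\log(1/p)}{\log(1/a)}.
\]
In particular, as $a\uparrow 1$ outside $\cN$,
\[
\reg(\nu_a)\sim\frac{\log 2}{1-a}\qquad\text{and}\qquad\fdim(\nu_a)\sim 2s_a.
\]
\end{thm}

More generally, take distinct real numbers $t_1,\ldots,t_m$, $m\ge2$, and a probability vector $p=(p_1,\ldots,p_m)$ with positive entries. Let $\mu_{a,t}^p$ be the self-similar measure with weights $p$ for the homogeneous system $\{ax+t_i\}_{i=1}^m$. Then
\begin{equation}\label{eq:product}
\wh\mu_{a,t}^p(\xi)=\prod_{j=0}^\infty\Phi(a^j\xi),\qquad\text{where }\Phi(u)=\sum_{i=1}^m p_i\,e(t_iu).
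\end{equation}
The role of $\log 2$ is now played by
\begin{equation}\label{eq:lambda}
\lambda=\lambda(t,p)=-\lim_{T\to\infty}\frac1T\int_0^T\log|\Phi(u)|\,du\in(0,\infty).
\end{equation}
For integer digits, $e^{-\lambda}$ is the Mahler measure of $\sum_i p_iz^{t_i}$.

\begin{thm}\label{thm:homogeneous}
For all $t,p$ as above and every $a\in(0,1)$, we have $\fdim(\mu_{a,t}^p)\le2\lambda/\log(1/a)$. Moreover, with the same set $\cN$,
\[
\lim_{a\uparrow1,\ a\notin\cN}(1-a)\reg(\mu_{a,t}^p)=\lim_{a\uparrow1,\ a\notin\cN}\tfrac12(1-a)\fdim(\mu_{a,t}^p)=\lambda.
\]
\end{thm}

Some comments are in order.
\begin{enumerate}
\item The set $\cN$ depends on neither the digits nor the weights.
\item Regularity is preserved by $C^\infty$ diffeomorphisms of $\R$. By \eqref{eq:reg}, the same asymptotics therefore hold for the Fourier dimension of all such images of $\mu^p_{a,t}$.
\item We say nothing new about any specific $a$. Since $\fdim(\nu_a)=0$ when $1/a$ is a Salem number (see \cite[Section 5]{PSS}), removing $\cN$ would prove that Salem numbers do not accumulate at $1$. The rate of convergence given by our proof is very slow, and we do not track it.
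\end{enumerate}

The upper bound in Theorem \ref{thm:homogeneous} is the decay rate at a \emph{typical} frequency. The content of the theorem is that the \emph{worst} frequency behaves in almost the same way. This rests on the following statement.

\begin{thm}\label{thm:equi}
There is a Lebesgue null set $\cN\subset(0,1)$ with the following property. For every $\e>0$ there is $a_0<1$ such that, if $a\in(a_0,1)\setminus\cN$ and $\xi$ is any real number with $|\xi|$ large enough in terms of $a$ and $\e$, then
\[
\Big|\sum_{j=0}^{K-1}e(\xi a^j)\Big|\le\e\,\frac{\log|\xi|}{\log(1/a)}\qquad\text{for all }1\le K\le\frac{\log|\xi|}{\log(1/a)}.
\]
\end{thm}

By the Erd\H{o}s--Tur\'an inequality it follows that, for almost every $\theta>1$ close to $1$, the sequence $(u\theta^j)_{j\ge 0}$ has small asymptotic discrepancy modulo $1$ for \emph{every} $u\ne0$. Exact equidistribution is impossible, because for each $\theta>1$ there is $u\neq 0$ for which the sequence is not even dense \cite{deMathan,Pollington}. The Erd\H{o}s--Kahane argument counts sequences with nearly all of their terms close to integers, and so it only shows that a small proportion of the terms stay away from the integers.

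The method also applies without a convolution structure. Typical non-homogeneous self-similar measures on $\R$ are absolutely continuous in the supercritical range \cite{SSS}, and have some power Fourier decay \cite{Solomyak21}. In dimension at least three, smooth densities are known under a spectral gap assumption on the rotations \cite{LV}. We are not aware of an earlier version of Erd\H{o}s' theorem for non-homogeneous systems on the line.

\begin{thm}\label{thm:nonhom}
Let $p=(p_1,\ldots,p_m)$ be a probability vector with positive entries, and let $B\ge1$. There are $c_0>0$ and $a_0<1$ such that, for every $\beta\in[1,B]^m$ with $\min_i\beta_i=1$, the following holds for almost every $a\in(a_0,1)$. Whenever the maps $f_i(x)=a^{\beta_i}x+t_i$ have no common fixed point, their self-similar measure $\mu$ with weights $p$ satisfies
\[
\reg(\mu)\ge(1-a)^{-c_0}.
\]
\end{thm}

By Fubini's theorem, the density is thus $C^k$ for almost every vector of ratios $(a_1,\ldots,a_m)$ which satisfies $\log a_i/\log a_j\le B$ for all $i,j$ and is close enough to $(1,\ldots,1)$ in terms of $k,p,B$. We do not expect the rate in Theorem \ref{thm:nonhom} to be sharp.

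Let us outline the proof of Theorem \ref{thm:equi}. Cut the indices $j$ into long blocks, and suppose that the average of $e(\xi a^j)$ is large on many blocks. Pick one random index from each of these, and let $X(a)$ be the sum of the corresponding powers $a^j$. Then $X(a)$ has a Fourier coefficient at $\xi$ which is very large compared with its entropy. If this happens for many nearby values of $a$, then linearizing in $a$ shows that the \emph{planar} law of $(X(a),X'(a))$ has very many large Fourier coefficients. For most $a$ this is excluded by the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, which is the only deep result we use. The sparseness of $X$ keeps all exponents uniform as $a\uparrow1$.

Restricted projection theorems have been used to prove effective results in homogeneous dynamics since \cite{LM}. They are closely related to estimates for families of curves with bounded order of tangency \cite{Zahl}, and such bounds serve here as a substitute for transversality. Linearizing at about the square root of the scale is familiar from the counting of rational points near curves; see for example \cite{BY}.

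We write $A\lesssim A'$ if $A\le CA'$, and specify in each section what $C$ may depend on. Logarithms are natural.

\section{Fourier decay outside of a small set of parameters}

Fix an integer $R\ge3$. In this section implicit constants depend only on $R$, and $\delta>0$ is small in terms of $R$. We identify a real polynomial $P$ of degree less than $R$ with the vector $(P(0),P'(0),\ldots,P^{(R-1)}(0))\in\R^R$. Let $\Gamma(t)=(t,t^2/2!,\ldots,t^R/R!)$, and for $t\in[-1,1]$ put
\[
\pi_t(P)=(P(t),P'(t))=(\langle P,\Gamma'(t)\rangle,\langle P,\Gamma''(t)\rangle).
\]
Up to a uniformly bi-Lipschitz linear map, $\pi_t$ is the orthogonal projection onto the plane spanned by $\Gamma'(t)$ and $\Gamma''(t)$. For $t\in\delta\Z\cap[-1,1]$, let $\mathbb T_t$ be a partition of $\R^R$ into $\delta\times\delta\times1\times\cdots\times1$ boxes whose two short sides are parallel to this plane. The following is \cite[Theorem 2.1]{GGW} in the case of projections to planes.

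\begin{thm}[Gan, Guo, Wang]\label{thm:GGW}
Let $\alpha\in(0,2)$ and $\e>0$. Let $\vartheta$ be a non-zero finite measure on the unit ball of $\R^R$ such that $\vartheta(B(Q,r))\le Ar^\alpha$ for all $Q$ and all $r>0$. Let $\mathbb W\subset\bigcup_t\mathbb T_t$, and suppose that each point of the support of $\vartheta$ lies in at least $\delta^{\e-1}$ boxes of $\mathbb W$. Then
\[
|\mathbb W|\ge c(R,\alpha,\e)\,\vartheta(\R^R)\,A^{-1}\,\delta^{-1-\alpha+C_R\sqrt\e},
\]
where $c(R,\alpha,\e)>0$, and $C_R$ depends only on $R$.
\end{thm}

We say that a probability measure $\vartheta$ on $B(0,1/2)\subset\R^R$ is \emph{$\delta$-spread} if
\[
\vartheta(B(Q,r))\le\delta^{-1/40}r^2\qquad\text{for all }Q\in\R^R,\ r\ge\delta.
\]
A square of the grid of side $\delta$ in $\R^2$ is \emph{heavy for $t$} if the push-forward $\pi_t\vartheta$ gives it mass at least $\delta^{1.9}$. There are at most $\delta^{-1.9}$ such squares.

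\begin{lemma}\label{lem:heavy}
There is $\eta_0=\eta_0(R)>0$ such that the following holds for every $\delta$-spread measure $\vartheta$. The set of $t\in[-1,1]$ for which the heavy squares have total $\pi_t\vartheta$-mass at least $\delta^{\eta_0}$ has Lebesgue measure at most $\delta^{\eta_0}$.
\end{lemma}

\begin{proof}
Suppose not. Then $\gtrsim\delta^{\eta_0-1}$ points $t'\in\delta\Z\cap[-1,1]$ are within distance $\delta$ of some $t$ in this set. For each such $t'$ choose one such $t$, and take the boxes of $\mathbb T_{t'}$ which meet the $\delta$-neighborhood of
\[
\{P\in B(0,1/2):\pi_t(P)\text{ lies in a square which is heavy for }t\}.
\]
Each heavy square accounts for $O(1)$ boxes, so the resulting family $\mathbb W$ has $|\mathbb W|\lesssim\delta^{-2.9}$.

Let $\vartheta'$ be the convolution of $\vartheta$ with normalized Lebesgue measure on $B(0,\delta)$. Then $\vartheta'(B(Q,r))\lesssim\delta^{-1/40}r^{1.99}$ for all $r>0$. The function $H=\sum_{T\in\mathbb W}\mathbf 1_T$ satisfies $H\lesssim\delta^{-1}$ and $\int H\,d\vartheta'\gtrsim\delta^{2\eta_0-1}$. Hence $H\ge\delta^{3\eta_0-1}$ on a compact set of $\vartheta'$-measure $\gtrsim\delta^{2\eta_0}$. Applying Theorem \ref{thm:GGW} to the restriction of $\vartheta'$ to this set gives
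\[
\delta^{-2.9}\ge c(R,\eta_0)\,\delta^{2\eta_0+0.025-2.99+C_R\sqrt{3\eta_0}}.
\]
If $\eta_0$ is small enough in terms of $R$, this fails for small $\delta$.
\end{proof}

The lemma controls Fourier coefficients only on average. We now turn it into a bound at all frequencies of size about $1/\delta$ simultaneously.

\begin{prop}\label{prop:spikes}
There is $\eta=\eta(R)\in(0,1/100]$ such that, for every $\delta$-spread measure $\vartheta$, the set
\[
E=\Big\{t\in[-1,1]:\max_{\delta^{-0.98}\le|\xi|\le\delta^{-1}}\Big|\int e(\xi P(t))\,d\vartheta(P)\Big|\ge\delta^\eta\Big\}
\]
has Lebesgue measure at most $\delta^\eta$.
\end{prop}

\begin{proof}
Let $\eta=\min(\eta_0/2,1/100)$, and suppose that $E$ has measure larger than $\delta^\eta$. Divide $[-1,1]$ into equal intervals of length between $\delta^{0.6}/2$ and $\delta^{0.6}$. Call one of them \emph{rich} if $E$ occupies a proportion at least $\delta^\eta/4$ of it. The rich intervals have total length at least $\delta^\eta/2>\delta^{\eta_0}$. By Lemma \ref{lem:heavy}, there is a point $t$ in a rich interval $I$ for which the heavy squares have total mass less than $\delta^{\eta_0}$. Let $\vartheta_0$ be the restriction of $\pi_t\vartheta$ to the remaining squares.

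Choose $\delta^{0.95}$-separated points $t_1,\ldots,t_N\in E\cap I$ with
\begin{equation}\label{eq:many}
N\gtrsim\delta^{\eta-0.35}.
\end{equation}
Let $\xi_j$ be a frequency witnessing that $t_j\in E$, and put $w_j=\xi_j\cdot(1,t_j-t)\in\R^2$. Clearly $|w_j|\le2/\delta$. These vectors are $1$-separated. Indeed, if $|w_i-w_j|<1$, then
\[
|\xi_i(t_i-t_j)|\le|\xi_i(t_i-t)-\xi_j(t_j-t)|+|\xi_i-\xi_j|\,|t_j-t|<2,
\]
while the left-hand side is at least $\delta^{-0.03}$ if $i\neq j$. By Taylor's theorem,
\[
\xi_jP(t_j)=\langle w_j,\pi_t(P)\rangle+O(\delta^{0.2})\qquad\text{for }P\in B(0,1/2).
\]
It follows that $|\wh{\vartheta}_0(w_j)|\ge\delta^\eta-O(\delta^{0.2})-\delta^{\eta_0}\ge\delta^\eta/2$ for all $j$.

We finish with a large sieve argument. Choose numbers $c_j$ of modulus $1$ such that $G(x)=\sum_jc_j\,e(\langle w_j,x\rangle)$ satisfies $\int G\,d\vartheta_0\ge N\delta^\eta/2$. The measure $\vartheta_0$ is supported in $B(0,3)$. Since the $w_j$ are $1$-separated and of size $O(1/\delta)$,
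\[
\int_{B(0,4)}\big(|G|^2+\delta^2|\nabla G|^2+\delta^4|\nabla^2G|^2\big)\,dx\lesssim N.
\]
The Sobolev inequality on each grid square $U$ meeting $B(0,3)$ then gives $\sum_U\sup_U|G|^2\lesssim\delta^{-2}N$. Also, $\sum_U\vartheta_0(U)^2\le\delta^{1.9}$. By Cauchy--Schwarz,
\[
N^2\delta^{2\eta}\lesssim\delta^{1.9}\,\delta^{-2}N.
\]
Thus $N\lesssim\delta^{-0.1-2\eta}$, which contradicts \eqref{eq:many}.
\end{proof}

\section{Equidistribution of geometric progressions}

We prove a statement that covers both Theorem \ref{thm:equi} and the needs of Section \ref{sec:nonhom}. Let $g\ge2$ and $i\ge0$ be integers. A probability measure on $\R$ is \emph{$(g,i)$-admissible} if it is supported in $[ig,(i+2)g]$ and is the convolution of some probability measure with the uniform measure on $\{0,1,\ldots,q-1\}$, for some $q\ge g^{1/3}$. The basic example is the uniform measure on the integers of $[ig,(i+1)g)$.

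Given $\e\in(0,1)$, we set
\[
\gamma=\e/36,\qquad J_g=\{a\in(0,1):g^{\gamma/2}\le a^{-g}\le g^{\gamma}\}.
\]
For large $g$ the intervals $J_g$ and $J_{g+1}$ overlap, and they approach $1$. Hence $\bigcup_{g\ge g_0}J_g$ contains an interval $(a_0,1)$, for any $g_0$. In this section implicit constants depend only on $\e$ and $g$.

\begin{prop}\label{prop:main}
For every $\e\in(0,1)$ there are $c\in(0,1)$ and $g_0$ such that the following holds for $g\ge g_0$ and $n\ge n_0(\e,g)$. Let $\zeta_i$ be $(g,i)$-admissible for $0\le i<n$. Then the set of $a\in J_g$ for which there exists $\xi$ with
\[
a^{-gn}\le|\xi|\le a^{-g(n+2)}\quad\text{and}\quad\#\Big\{0\le i<n:\Big|\int e(\xi a^y)\,d\zeta_i(y)\Big|\ge\e\Big\}\ge\e n
\]
has Lebesgue measure at most $g^{-cn}$.
\end{prop}

It is convenient to use the variable $\tau=\log(1/a)$. The next lemma supplies the non-concentration needed for Proposition \ref{prop:spikes}. What matters is that the number $D$ of derivatives does not depend on $g$.

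\begin{lemma}\label{lem:jets}
Let $M=\lceil4/\gamma\rceil+2$ and $D=2M$, and let $g$ be large in terms of $\e$. Let $S\subset[0,n)$ be a set of integers, any two of which differ by at least $3$, such that
\begin{equation}\label{eq:dense}
|S\cap[0,k)|\ge\e k/6\qquad\text{for }k=0,1,\ldots,n.
\end{equation}
Let $Y_i$, $i\in S$, be independent, where $Y_i$ has a $(g,i)$-admissible law, and put $X(\tau)=\sum_{i\in S}e^{-\tau Y_i}$. Suppose that $e^{-\tau}\in J_g$, and write $\Theta=e^{\tau g}$. Then, for every ball $\mathcal B\subset\R^{D+1}$ of radius $r\ge\Theta^{-n}$,
\[
\PP\big((X(\tau),X'(\tau),\ldots,X^{(D)}(\tau))\in\mathcal B\big)\lesssim n^{2D}r^2.
\]
\end{lemma}

\begin{proof}
By conditioning, we may assume that each $Y_i$ is uniform on an arithmetic progression in $[ig,(i+2)g]$ with difference $1$ and at least $g^{1/3}$ terms.

Consider two outcomes $(y_i)$ and $(\wt y_i)$ which first differ at $i=k$, and let $X,\wt X$ be the corresponding functions. Let $\Pi$ be the monic polynomial whose roots, listed with multiplicity, are $\wt y_k$ and the numbers $y_i,\wt y_i$ for $i\in S\cap(k,k+M)$. Its degree $d$ is at most $D$, and
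\begin{equation}\label{eq:annihilate}
\Pi\Big(-\frac{d}{d\tau}\Big)(X-\wt X)=\Pi(y_k)e^{-\tau y_k}+\sum_{i\in S,\ i\ge k+M}\big(\Pi(y_i)e^{-\tau y_i}-\Pi(\wt y_i)e^{-\tau\wt y_i}\big).
\end{equation}
We have $|y_k-\wt y_k|\ge1$, and the other roots are at distance at least $g$ from $y_k$. So $|\Pi(y_k)|\ge g^{d-1}$. If $i=k+l$ with $l\ge M$, and $y\in\{y_i,\wt y_i\}$, then
\[
|\Pi(y)|\le((l+2)g)^d,\qquad e^{-\tau(y-y_k)}\le\Theta^{-(l-2)}\le g^{-\gamma(l-2)/2}.
\]
The ratio of the sum in \eqref{eq:annihilate} to the first term is therefore at most
\[
2g\sum_{l\ge M}(l+2)^Dg^{-\gamma(l-2)/2}
\]
in absolute value. Since $\gamma(M-2)/2\ge2$, this is less than $1/2$ for large $g$. Hence \eqref{eq:annihilate} has absolute value at least $\Theta^{-k-2}/2$. The coefficients of $\Pi$ are $O(n^D)$. We conclude that the vectors of derivatives of orders $0,\ldots,D$ of $X$ and $\wt X$ at $\tau$ are at distance at least $b\,n^{-D}\Theta^{-k}$, for some $b=b(\e,g)\in(0,1)$.

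Now let $k_0$ be the least non-negative integer with $b\,n^{-D}\Theta^{-k_0}\le2r$. Then $k_0\le n$. All outcomes whose vector of derivatives lies in $\mathcal B$ agree on $S\cap[0,k_0)$. By \eqref{eq:dense}, their total probability is at most
\[
g^{-\e k_0/18}=g^{-2\gamma k_0}\le\Theta^{-2k_0}\lesssim n^{2D}r^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $R=200D$, and let $\eta=\eta(R)$ be given by Proposition \ref{prop:spikes}. These numbers depend only on $\e$. We take $g$ so large that Lemma \ref{lem:jets} applies and
\begin{equation}\label{eq:g-large}
g^{-\gamma\eta/2}\le\e.
\end{equation}

\emph{Step 1: selection of blocks.} Let $a$ and $\xi$ be as in the statement. Among the indices counted there, we can find a set $S_1$ of at least $\e n/3$ which are congruent modulo $3$. Let $i_0\in\{0,\ldots,n\}$ minimize the function $i\mapsto|S_1\cap[0,i)|-\e i/6$, and put
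\[
n'=n-i_0,\qquad S=(S_1\cap[i_0,n))-i_0.
\]
By minimality, $S$ satisfies \eqref{eq:dense} with $n'$ in place of $n$. Comparing with $i=0$ gives $|S_1\cap[0,i_0)|\le\e n/6$, so that $n'\ge|S|\ge\e n/6$.

Let $Y_i$, $i\in S$, be independent and such that $Y_i+i_0g$ has law $\zeta_{i+i_0}$, and define $X$ as in Lemma \ref{lem:jets}. Put $\tau=\log(1/a)$ and $\xi'=\xi a^{i_0g}$. By independence,
\begin{equation}\label{eq:spike}
|\EE\,e(\xi'X(\tau))|\ge\e^{n'},\qquad e^{\tau gn'}\le|\xi'|\le e^{\tau g(n'+2)}.
\end{equation}
There are at most $(n+1)2^n$ possible pairs $(i_0,S)$. We fix one of them, and estimate the measure of the set $\mathcal E$ of all $\tau$ such that $e^{-\tau}\in J_g$ and \eqref{eq:spike} holds for some $\xi'$.

\emph{Step 2: localization.} Fix $\tau_1$ with $e^{-\tau_1}\in J_g$, and put
\[
\Theta=e^{\tau_1g},\qquad\delta=\Theta^{-1.01n'},\qquad\rho=\delta^{2/R}.
\]
Note that $\delta$ and $\rho$ are exponentially small in $n$. The derivatives of $X$ of order at most $R$ are $O(1)$ on $[\tau_1-\rho,\tau_1+\rho]$. Hence, for a suitable $A=A(\e,g)\ge1$, the random polynomial
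\[
P(t)=\frac1A\sum_{k=0}^{R-1}X^{(k)}(\tau_1)\frac{(\rho t)^k}{k!}
\]
lies in $B(0,1/2)$, and
\begin{equation}\label{eq:taylor}
X(\tau_1+\rho t)=AP(t)+O(\delta^2)\qquad\text{for }|t|\le1.
\end{equation}

We claim that the law $\vartheta$ of $P$ is $\delta$-spread when $n$ is large. If $P$ lies in a given ball of radius $r\ge\delta$, then $(X(\tau_1),\ldots,X^{(D)}(\tau_1))$ lies in a given ball of radius
\[
A\rho^{-D}r=A\delta^{-0.01}r\ge\delta^{0.99}\ge\Theta^{-n'}.
\]
By Lemma \ref{lem:jets} this has probability $\lesssim n^{2D}\delta^{-0.02}r^2$, which proves the claim.

Suppose that $\tau=\tau_1+\rho t\in\mathcal E$ with $|t|\le1$, and let $\xi'$ be as in \eqref{eq:spike}. Then $|A\xi'|$ is comparable to $\Theta^{n'}=\delta^{-100/101}$, so it lies in $[\delta^{-0.98},\delta^{-1}]$ for large $n$. By \eqref{eq:g-large} we have $\e\ge\Theta^{-\eta}$. Together with \eqref{eq:taylor}, this gives
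\[
|\EE\,e(A\xi'P(t))|\ge\Theta^{-\eta n'}-O(\delta)\ge\delta^\eta.
\]
By Proposition \ref{prop:spikes}, the proportion of $[\tau_1-\rho,\tau_1+\rho]$ occupied by $\mathcal E$ is at most
\[
\delta^\eta\le g^{-\gamma\eta n'/2}\le g^{-\gamma\eta\e n/12}.
\]

\emph{Step 3: summation.} The range of $\tau$ can be covered by intervals of this kind with multiplicity at most two. Their total length is at most $1$ when $g$ and then $n$ are large. Hence $\mathcal E$ has measure at most $g^{-\gamma\eta\e n/12}$. The map $\tau\mapsto e^{-\tau}$ does not increase measure, so the set in the statement has measure at most $(n+1)2^ng^{-\gamma\eta\e n/12}$. For $g$ large in terms of $\e$ this is at most $g^{-cn}$, with $c=\gamma\eta\e/24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Fix $\e\in(0,1)$ and $g\ge g_0(\e)$, and let $\zeta_i$ be uniform on the integers of $[ig,(i+1)g)$. By Proposition \ref{prop:main} and the Borel--Cantelli lemma, there is a null set $\cN_{\e,g}$ such that each $a\in J_g\setminus\cN_{\e,g}$ lies in the set described there for only finitely many $n$.

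For such $a$ and large $|\xi|$, define $n$ by $a^{-gn}\le|\xi|<a^{-g(n+1)}$. If $K\le\log|\xi|/\log(1/a)$, then $[0,K)$ consists of at most $n$ complete blocks and fewer than $g$ further indices. Therefore
\[
\Big|\sum_{j=0}^{K-1}e(\xi a^j)\Big|\le2\e gn+g\le3\e\,\frac{\log|\xi|}{\log(1/a)}.
\]
The theorem follows by letting $\cN$ be the union of the sets $\cN_{\e,g}$ over rational $\e\in(0,1)$ and $g\ge g_0(\e)$.
\end{proof}

\section{Smoothness of homogeneous self-similar measures}

We begin by justifying \eqref{eq:lambda}. For $\kappa>0$, let $\phi_\kappa=\log\max(|\Phi|,\kappa)$. By Weierstrass' theorem, $\phi_\kappa$ is a uniform limit of polynomials in $|\Phi|^2$. These are trigonometric polynomials with real frequencies, so $\phi_\kappa$ has a mean value. The translates of $\Phi$ belong to the family $\{\sum_ip_iz_ie(t_iu):|z_i|=1\}$, which is a compact family of non-zero entire functions. Hence $\log|\Phi|$ is uniformly integrable over unit intervals. It follows that the limit in \eqref{eq:lambda} exists and is finite, and that the mean of $\phi_\kappa$ tends to $-\lambda$ as $\kappa\downarrow0$. By Jensen's inequality, $-2\lambda\le\log\sum_ip_i^2<0$.

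\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
Write $\mu=\mu_{a,t}^p$. For the upper bound, let $\ell(T)=T^{-1}\int_T^{2T}\log|\Phi|$. This function is bounded on $(0,\infty)$, tends to $-\lambda$ as $T\to\infty$, and is $O(T)$ as $T\to0$. By \eqref{eq:product},
\[
\frac1T\int_T^{2T}\log|\wh\mu(\xi)|\,d\xi=\sum_{j=0}^\infty\ell(a^jT)=-(\lambda+o(1))\frac{\log T}{\log(1/a)}\qquad\text{as }T\to\infty.
\]
So a bound $\wh\mu(\xi)=O(|\xi|^{-\sigma})$ forces $\sigma\le\lambda/\log(1/a)$.

For the lower bound, fix $\e>0$. Choose $\kappa$ so that the mean of $\phi_\kappa$ is at most $-\lambda+\e$. Then choose a real-valued trigonometric polynomial
\[
\psi(u)=b_0+\sum_{k=1}^{k_1}b_k\,e(v_ku),\qquad v_k\in\R\setminus\{0\},
\]
with $\phi_\kappa+\e\le\psi\le\phi_\kappa+2\e$. Thus $b_0\le-\lambda+3\e$, and $\psi$ does not depend on $a$.

Let $N=\lfloor\log|\xi|/\log(1/a)\rfloor$. Replacing $\xi$ by $v_k\xi$ changes $N$ by an amount which is bounded independently of $\xi$. We apply Theorem \ref{thm:equi} to the frequencies $v_k\xi$, with $\e/(1+\sum_k|b_k|)$ in place of $\e$. For $a\notin\cN$ close enough to $1$, we obtain
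\[
\log|\wh\mu(\xi)|\le\sum_{j=0}^{N-1}\psi(a^j\xi)\le(-\lambda+4\e)N+O(1)\qquad\text{as }|\xi|\to\infty.
\]
Hence $\frac12\fdim(\mu)\ge(\lambda-4\e)/\log(1/a)$. If also $\log(1/a)\le\e$, then \eqref{eq:reg} gives
\begin{equation}\label{eq:lower}
\reg(\mu)\ge\frac{\lambda-5\e}{\log(1/a)}.
\end{equation}
Since $\log(1/a)\sim1-a$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BC}]
Here $|\Phi(u)|=|p+(1-p)e(2u)|$, so Jensen's formula gives $\lambda=\log(1/p)$ for $p\ge1/2$. The upper bounds follow from Theorem \ref{thm:homogeneous} and \eqref{eq:reg}.

It remains to check that the lower bound is uniform in $p$. Since $\psi\ge\phi_\kappa+\e$, the inequality $\psi\ge\log|\Phi|$ persists when $p$ is slightly perturbed. So \eqref{eq:lower} holds, with the same right-hand side and the same range of $a$, for all weights in a neighborhood of $p$. We conclude using the continuity of $\log(1/p)$ and the compactness of $[1/2,e^{-\e}]$. For $p>e^{-\e}$ the lower bound is trivial.
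\end{proof}

\section{Smoothness of non-homogeneous self-similar measures}\label{sec:nonhom}

We now prove Theorem \ref{thm:nonhom}. We bound $\wh\mu$ by an average of products of cosines along a random walk, by pairing words which have the same contraction ratio. This device is standard; compare \cite{SSS,Solomyak21}. The walk has far too many trajectories to apply Proposition \ref{prop:main} to each one, so we apply it to coarse descriptions of them. In this section implicit constants, and the constants $C_i$ and $c_i$, depend only on $p$ and $B$.

\begin{proof}[Proof of Theorem \ref{thm:nonhom}]
\emph{Step 1: a random product.} Choose $i_1,i_2$ such that $f_{i_1}$ and $f_{i_2}$ have different fixed points. Then $\Delta=f_{i_1}f_{i_2}(0)-f_{i_2}f_{i_1}(0)\ne0$. Let $W_{jk}(u)=|\cos\pi u|$ if $\{j,k\}=\{i_1,i_2\}$, and $W_{jk}=1$ otherwise. Using self-similarity twice, and adding the terms $(i_1,i_2)$ and $(i_2,i_1)$ before taking absolute values, we get
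\[
|\wh\mu(\xi/\Delta)|\le\sum_{j,k}p_jp_kW_{jk}(\xi)\,|\wh\mu(a^{\beta_j+\beta_k}\xi/\Delta)|.
\]
Let $\omega_1,\omega_2,\ldots$ be independent pairs of letters with law $p\times p$. Let $Z_k\in\Z^m$ count the occurrences of each letter in $\omega_1,\ldots,\omega_k$. Iterating,
\begin{equation}\label{eq:walk}
|\wh\mu(\xi/\Delta)|\le\EE\prod_{k\ge0}W_{\omega_{k+1}}\big(\xi a^{\langle\beta,Z_k\rangle}\big).
\end{equation}

\emph{Step 2: decay away from bad cubes.} Let $L\ge2$ and $N$ be integers, to be chosen below. Partition $\Z^m$ into the cubes $Lv+\{0,\ldots,L-1\}^m$, $v\in\Z^m$. Let $U_1,U_2,\ldots$ be uniform on $\{0,\ldots,L-1\}$, independent of each other and of the walk. We observe the walk at the times $T_l=2lL^2+U_l$, and write $V_l=Z_{T_l}$ for $1\le l\le N$ and $V_0=0$. Let $\cF_l$ be generated by $U_1,\ldots,U_l$ and the $\omega_k$ with $k\le(2l+1)L^2$.

The sum of the coordinates of $V_l$ determines $U_l$. So the usual bound for multinomial probabilities gives
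\[
\PP(V_l=z\mid\cF_{l-1})\lesssim L^{-1}L^{-(m-1)}=L^{-m}\qquad\text{for all }z.
\]
Also, by Chebyshev's inequality, given $\cF_{l-1}$ there are $O(1)$ cubes whose union contains $V_l$ with probability at least $3/4$.

Given $a$ and $\xi$, call $z\in\Z^m$ \emph{resonant} if $\xi a^{\langle\beta,z\rangle}$ is within $\kappa$ of an integer. Call a cube \emph{bad} if more than $4\kappa L^m$ of its points are resonant. By the previous paragraph, we can fix $\kappa=\kappa(p)\in(0,1/4)$ such that, given $\cF_{l-1}$, the probability that $V_l$ is resonant and its cube is not bad is at most $1/2$.

Let $I_l$ be the indicator of the event that $V_l$ is non-resonant or in a bad cube, and moreover $\omega_{T_l+1}\in\{(i_1,i_2),(i_2,i_1)\}$. It is $\cF_l$-measurable, and $\EE(I_l\mid\cF_{l-1})\ge p_*:=\min_jp_j^2$. By Azuma's inequality, $\sum_{l\le N}I_l\ge p_*N/2$ outside an event of probability at most $e^{-c_1N}$.

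Call the trajectory $(V_l)_{l\le N}$ \emph{tame} if
\[
\sum_{l=1}^N|V_l-V_{l-1}-4L^2p|\le C_1LN.
\]
We have $V_l=Z_{2lL^2}+O(L)$. The variables $L^{-1}|Z_{2lL^2}-Z_{2(l-1)L^2}-4L^2p|$ are independent, and have exponential moment $O(1)$ by Hoeffding's inequality. So we can fix $C_1$ such that the trajectory is tame with probability at least $1-e^{-N}$.

Suppose now that $a$ and $\xi$ are such that
\begin{equation}\label{eq:few-bad}
\#\{1\le l\le N:V_l\text{ is in a bad cube}\}\le p_*N/4\quad\text{for every tame trajectory}.
\end{equation}
Then, outside an event of probability $e^{-c_1N}+e^{-N}$, at least $p_*N/4$ factors in \eqref{eq:walk} are at most $\cos\pi\kappa$. Hence
\begin{equation}\label{eq:decay}
|\wh\mu(\xi/\Delta)|\le3e^{-c_2N}.
\end{equation}
Note that \eqref{eq:few-bad} does not involve the translations $t_i$.

\emph{Step 3: choice of parameters.} By the Erd\H{o}s--Tur\'an inequality, there are $H\ge1$ and $\e_1>0$, depending only on $\kappa$, such that for each bad cube $Q$ there is an integer $1\le h\le H$ with
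\begin{equation}\label{eq:bias}
\Big|L^{-m}\sum_{z\in Q}e\big(h\xi a^{\langle\beta,z\rangle}\big)\Big|\ge\e_1.
\end{equation}
Let $\e=\min(\e_1,p_*/(64BH))$. Let $c$ and $J_g$ be as in Proposition \ref{prop:main} for this $\e$, and put $c_0=c/(8(m+1))$. Take $g$ large in terms of $p$ and $B$, and $n$ large in terms of $g$. We consider $a\in J_g$ and $a^{-gn}\le|\xi|<a^{-g(n+1)}$, and set
\[
L=\lceil g^{1/2-c_0}\rceil,\qquad N=\Big\lfloor\frac{gn}{7BL^2}\Big\rfloor.
\]
Then $L\ge g^{1/3}$, $mBL\le g$, $H\le a^{-g}$ and
\[
n\le\frac{gn}{8BL^2}\le N\le g^{2c_0}n.
\]

Define the \emph{level} of a cube $Q$ as $\lfloor\min_{z\in Q}\langle\beta,z\rangle/g\rfloor$. Let $\zeta_Q$ be the image of the uniform measure on $Q$ under $z\mapsto\langle\beta,z\rangle$. If $Q$ has level $i\ge0$, then $\zeta_Q$ is $(g,i)$-admissible, because some $\beta_j$ equals $1$. Along any trajectory,
\[
\langle\beta,V_l\rangle\le6BlL^2<gn,\qquad\langle\beta,V_{l+1}-V_l\rangle\ge2L^2.
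\]
Hence the cubes containing the points $V_l$ have levels in $[0,n)$, and each level occurs for at most $2g/L^2$ values of $l$.

\emph{Step 4: counting.} A \emph{chain} is a sequence of cubes $Q_1,\ldots,Q_k$ of distinct levels such that, for some tame trajectory and some $1\le l_1<\cdots<l_k\le N$, we have $V_{l_j}\in Q_j$ for all $j$. This notion does not depend on $a$ or $\xi$.

Let us count the chains. Since $k\le n\le N$, there are at most $(3N/n)^n$ choices for the indices $l_j$. Given these, write the corner of $Q_j$ as $L(v_j+\lfloor4l_jLp\rfloor)$ with $v_j\in\Z^m$, and put $v_0=0$. Tameness gives $\sum_j|v_j-v_{j-1}|\lesssim N$. The number of points of $\Z^{mn}$ with $\ell^1$ norm $O(N)$ is at most $(C_2N/n)^{mn}$. So the number of chains is at most
\[
(C_3g^{2c_0})^{(m+1)n}\le g^{cn/2}.
\]

Suppose that \eqref{eq:few-bad} fails for $a$ and $\xi$. Then some tame trajectory visits bad cubes of at least
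\[
\frac{p_*N/4}{2g/L^2}\ge\frac{p_*n}{64B}
\]
distinct levels. By pigeonholing, there is a chain of at least $\e n$ cubes which satisfy \eqref{eq:bias} with the same $h$. Moreover, $a^{-gn}\le|h\xi|\le a^{-g(n+2)}$. Let $\zeta_i=\zeta_Q$ if the chain has a cube $Q$ of level $i$, and otherwise let $\zeta_i$ be uniform on the integers of $[ig,(i+1)g)$. Then $a$ belongs to the set of Proposition \ref{prop:main} for these measures, which depend only on the chain.

Summing over chains, the set of $a\in J_g$ for which \eqref{eq:few-bad} fails for some $\xi$ in our range has measure at most $g^{-cn/2}$. By the Borel--Cantelli lemma, for almost every $a\in J_g$ the estimate \eqref{eq:decay} holds for all large $|\xi|$ and all translations allowed in the theorem.

Finally, $N\gtrsim g^{2c_0}n$ and $\log|\xi|\le(n+1)\log g$. Thus $\fdim(\mu)\gtrsim g^{2c_0}/\log g$, and \eqref{eq:reg} gives $\reg(\mu)\ge g^{c_0}$ if $g$ is large. For large $g$ we also have $g\ge1/(1-a)$ on $J_g$. All the conditions imposed on $g$ depend only on $p$ and $B$, and the corresponding intervals $J_g$ cover an interval $(a_0,1)$. This completes the proof.
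\end{proof}

\end{document}
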